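# When does a self-normalized sum converge? Breiman's problem without moment assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let X and Y ≥ 0 be independent. We determine all pairs (X,Y) for which ΣXᵢYᵢ/ΣYᵢ converges in law, with no moment assumption. Unless X is Cauchy or constant, convergence forces Y to have a regularly varying tail or to be relatively stable. The analogous result holds when the sum is divided by any ℓᵖ norm of the weights, 1 ≤ p < ∞. The main tool is a Tauberian theorem along rough complex curves, which turns convergence of a ratio of two arbitrarily dependent sums into a linear condition. We also prove the Logan–Mallows–Rice–Shepp conjecture for every ℓᵖ norm, 1 < p < ∞, and answer a question of Letac and Piccioni on Dirichlet means.

## 1. Introduction

Let $(U_i,V_i)$ be iid copies of a real pair $(U,V)$, where $V\ge0$, $P(V>0)>0$, and $U=0$ on $\{V=0\}$. Fix $1\le p<\infty$ and put, with $0/0=0$,
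$$T_n=\frac{U_1+\dots+U_n}{(V_1+\dots+V_n)^{1/p}},\qquad \Phi(s)=1-Ee^{-sV}.$$
The function $\Phi$ is regularly varying at $0$ with index $\beta\in[0,1)$ exactly when $P(V>x)$ is regularly varying with index $-\beta$. Index $1$ means that $E\min(V,x)$ is slowly varying, that is, $V$ is relatively stable [1].

### Known results

*Breiman's problem* [2] is the case $p=1$, $U=XY$, $V=Y$, with $X$ and $Y$ independent. Breiman conjectured that a nondegenerate limit for one integrable mark $X$ forces regular variation of the tail of $Y$. Mason and Zinn [14] proved this under a moment of order greater than two. Kevei and Mason [8] proved it under a regularity condition on the characteristic function of $X$.

Lenzi [10] recently proved it for all integrable $X$, and showed by an example that it fails for Cauchy marks. Pavlenkov [15] gave subsequential versions, also for integrable marks. These results do not say what happens for the other non-integrable marks.

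*Logan, Mallows, Rice and Shepp* [13] studied $U=Z$, $V=|Z|^p$ for general $p$, and conjectured that the nontrivial limits all come from stable laws. For $p=2$, Giné, Götze and Mason [7] settled the case of a standard normal limit, and Chistyakov and Götze [3] settled the full conjecture. I know of no proof for $1<p\ne2$.

*Letac and Piccioni* [11] asked whether two Dirichlet means with the same base law and different intensities can have the same law only when the base law is Cauchy. They proved this for various special pairs of intensities. The pair $(0,1)$ is due to Lijoi and Regazzini [12].

### New results

For real random variables $X$ and $T$, and $u\ge0$, write
$$\chi(u)=Ee^{iu^{1/p}X},\qquad \tau(u)=Ee^{iu^{1/p}T}.$$
Call $X$ *strictly $p$-stable* if $\chi$ is *exponential*, meaning $\chi(u)=e^{-cu}$ for some $c\in\mathbb C$. For $p=1$ this says that $X$ is Cauchy or constant. For such marks $\sum X_iY_i/(\sum Y_i^p)^{1/p}\Rightarrow X$ whatever the law of $Y$. They are the only exceptions.

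**Theorem 1.** Let $X$ and $Y\ge0$ be independent, $U=XY$ and $V=Y^p$. Suppose that $X$ is not strictly $p$-stable. Then $T_n$ converges in law if and only if one of the following holds.

**(a)** $\Phi$ is regularly varying at $0$ with index $\beta\in(0,1]$, and $\kappa=\lim_{s\downarrow0}(1-Ee^{is^{1/p}XY})/\Phi(s)$ exists in $\mathbb C$.

**(b)** $P(Y>x)$ is slowly varying, and $P(|X|Y>x\ge Y)=o(P(Y>x))$.

In case (b) the limit is $X$. In case (a), with $n\Phi(1/a_n)\to1$,
$$\Big(a_n^{-1/p}\sum_{i\le n}U_i,\ a_n^{-1}\sum_{i\le n}V_i\Big)\ \text{ converges in law,}\tag{1.1}$$
and the limit $T$ of $T_n$ is given by
$$\int_0^\infty e^{-wu}\tau(u)\,du=\frac{K'(w)}{\beta(\kappa+K(w))}.\tag{1.2}$$
Here $K(w)=\frac{\beta}{\Gamma(1-\beta)}\int_0^\infty\chi(y)(1-e^{-wy})y^{-\beta-1}dy$ if $\beta<1$, and $K(w)=w$ if $\beta=1$.

This contains Breiman's conjecture. It also includes limits that are not Poisson–Dirichlet means of $X$. For example, let $p=1$ and let $X,Y\ge0$ have a common law with tail asymptotic to $x^{-\beta}\log^{-2}x$, where $0<\beta<1$. Then $P(XY>x)\sim2EX^\beta\,P(Y>x)$, so $\kappa$ is twice its Poisson–Dirichlet value.

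**Theorem 2.** Let $1<p<\infty$, $U=Z$ and $V=|Z|^p$. If $T_n$ converges in law, then either $P(|Z|>x)$ is slowly varying, or $\Phi$ is regularly varying with positive index and (1.1) holds. In the second case $a_n^{-1/p}\sum_{i\le n}Z_i$ converges, without centering, to a strictly stable law (possibly degenerate).

For dependent pairs, convergence does not imply regular variation. Take $p=1$ and $(U,V)=W(S,S+S')$, with $S,S'$ iid positive stable and $W>0$ arbitrary and independent of them. Then the law of $T_n$ does not depend on $n$. What survives is a linear criterion. Put $\Lambda(\theta,q)=E[1-e^{i\theta U-qV}]$ and, for $\epsilon>0$,
$$\psi_\epsilon(s)=\Lambda((\epsilon s)^{1/p},s),\qquad \Xi_\epsilon(s)=\int_0^s\partial_q\Lambda((\epsilon x)^{1/p},x)\,dx,\qquad R(\epsilon)=\int_0^\infty e^{-y}\tau(\epsilon y)\,dy.$$

**Theorem 3.** Let $(U,V)$ be arbitrary. If
$$\lim_{s\downarrow0}\Xi_\epsilon(s)/\psi_\epsilon(s)=R(\epsilon)\quad\text{for all }\epsilon>0,\tag{1.3}$$
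then $T_n\Rightarrow T$. The converse holds provided that $P(|T|>x)=O(1/x)$ and $\liminf_{s\downarrow0}s\Phi'(s)/\Phi(s)>0$.

I do not know whether the two side conditions in the converse can be removed. Theorems 1 and 2 assume neither.

Finally, let $\alpha$ be a probability law on $\mathbb R^d$ with $\int\log(1+|x|)\,d\alpha<\infty$. Let $\mu_t$ be the law of the mean of a Dirichlet process with parameter $t\alpha$, and put $\mu_0=\alpha$.

**Theorem 4.** If $\mu_s=\mu_t$ for some $0\le s<t$, then every one-dimensional projection of $\alpha$ is Cauchy or degenerate.

The two new ingredients are Proposition 3.2 and Lemma 4.1. The integral formula (3.1) is of the kind used in [13, 3]. The use of rescaled limits follows the Drasin–Shea theory [6]. The comparison of two subsequential Mellin transforms, and the use of Landau's theorem in this problem, come from Lenzi [10]. Step 5 of Section 5 adapts Carleman's method for convolution equations.

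We write $\hat F(z)=\int_0^\infty F(x)x^{-z-1}dx$, and $\Gamma_a$ denotes a gamma variable of shape $a$. *Landau's theorem* says that the Laplace transform of a positive measure on a half-line is singular at its abscissa of convergence, when that abscissa is finite.

## 2. Profiles

Throughout, $s_k\downarrow0$ and $t_k=1/\Phi(s_k)$. Put $\iota_f(s)=sf'(s)/f(s)$ and $\iota=\iota_\Phi\in(0,1)$. Limits of $\iota$ are taken at $0$. If $\iota\to\beta$, then $\Phi$ is regularly varying with index $\beta$.

A *profile* is a limit $\phi(s)=\lim t_k\Phi(s_ks)$. The measures $t_k(1-e^{-y})P(s_kV\in dy)$ are probabilities on $[0,\infty]$. So every sequence $(s_k)$ has a subsequence giving a profile, and along it
$$\phi(s)=\mathsf d\,s+\int_{(0,\infty]}(1-e^{-sy})\,\nu(dy),\qquad t_kEF(s_kV)\to \mathsf d\,F'(0)+\int F\,d\nu.\tag{2.1}$$
Here $F$ is any continuous function on $[0,\infty]$ that vanishes and is differentiable at $0$.

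The set of profiles is compact and invariant under $\phi\mapsto\phi(\lambda\,\cdot)/\phi(\lambda)$. If $\limsup\iota=1$, then $\phi(s)=s$ is a profile. Call a profile *good* if $\limsup_{s\to\infty}\iota_\phi(s)>0$.

Say that $\Phi$ has *growth $b$* if $\Phi(\lambda s)\le C\lambda^b\Phi(s)$ for all $s>0$ and $\lambda\ge1$. This holds for every $b>\limsup\iota$.

**Lemma 2.1.** (i) Suppose $\Phi$ has growth $b<1$, and let $a>b$. Then $\mathsf d=0$, $E\min(1,(sV)^a)\le C\Phi(s)$, and $t_kEF(s_kV)\to\int F\,d\nu$ for every continuous $F$ on $[0,\infty]$ with $F(y)=O(y^a)$ at $0$.

(ii) If $0<\rho<1$ and $E\min(1,(sV)^\rho)\le C\Phi(s)$, then $\Phi$ has growth $b$ for some $b<\rho$.

*Proof.* Part (i) follows from $P(sV>y)\le2\Phi(s/y)\le Cy^{-b}\Phi(s)$ for $y\le1$. For (ii), let $I(s)=\int_s^\infty\Phi(x)x^{-\rho-1}dx$. Then
$$s^{-\rho}\Phi(s)\le I(s)\le Cs^{-\rho}E\min(1,(sV)^\rho)\le C's^{-\rho}\Phi(s)=-C'sI'(s).$$
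Hence $I(\lambda s)\le\lambda^{-1/C'}I(s)$, which gives the claim. ∎

We use *Deny's theorem* [5]. Let $\mu$ be a probability on $\mathbb R$ not carried by a proper closed subgroup, and let $c>0$. Then every continuous $f\ge0$ with $\int f(x+y)\mu(dy)=cf(x)$ is a nonnegative combination of the functions $e^{\beta x}$ with $\int e^{\beta y}\mu(dy)=c$. There are at most two such $\beta$.

**Lemma 2.2.** Suppose that $\iota$ does not converge.

(i) There are infinitely many nonconstant profiles, and some profile has $\nu((0,\infty))>0$.

(ii) If $s^\beta$ is a profile and $\beta>0$, then there is a good profile different from $s^\beta$.

(iii) Let $\mathcal Lf(s)=a\,sf'(s)+\int_1^\infty[f(\lambda s)-f(s)]\,\Pi(d\lambda)$. Here $a\in\mathbb R$, the measure $\Pi\ge0$ is absolutely continuous, $\int\min(1,\lambda-1)\,d\Pi<\infty$, and $(a,\Pi)\ne0$. There is no $c\in\mathbb R$ such that, for every nonconstant profile $\phi$, the equation $\mathcal Lf=cf$ holds with $f=\phi$ or with $f=s\phi'$.

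*Proof.* Let $\liminf\iota<\gamma<\limsup\iota$. There are $s_k\downarrow0$ with $\iota(s_k)=\gamma$ and $\iota'(s_k)\le0$. So there is a profile $\phi_\gamma$ with $\iota_{\phi_\gamma}(1)=\gamma$ and $\iota'_{\phi_\gamma}(1)\le0$.

For a nonnegative combination $\phi$ of powers, $\iota_\phi'(1)$ is the variance of the exponents. Thus, if $\phi_\gamma$ is such a combination, it equals $s^\gamma$. In particular $\phi_\gamma$ is not affine. This proves (i).

(ii) Let $(s_k)$ give the profile $s^\beta$, and fix $0<\delta<\min(\beta,\limsup|\iota-\beta|)$. Let $s_k'$ be the largest $s<s_k$ with $|\iota(s)-\beta|=\delta$. Then $s_k/s_k'\to\infty$. A profile along $(s_k')$ has $\iota_\phi(1)\neq\beta$ and $\iota_\phi\ge\beta-\delta$ on $[1,\infty)$.

(iii) Let $\xi$ be the Lévy process for which $se^{\xi_t}$ has generator $\mathcal L$. Then $e^{-ct}f(se^{\xi_t})$ is a nonnegative local martingale, so $Ef(se^{\xi_1})\le e^cf(s)$. This gives $E\phi(se^{\xi_1})<\infty$; when $f=s\phi'$, integrate against $ds/s$.

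For $t\le1$ we have $f(se^{\xi_t})\le\phi(se^{\xi_t})\le e^{|a|}\phi(se^{\xi_1})$. So the local martingale is a martingale, and $Ef(se^{\xi_1})=e^cf(s)$. By Deny's theorem, or directly if $\Pi=0$, $\phi$ is a nonnegative combination of $1$ and at most two fixed powers. This cannot hold for all the $\phi_\gamma$. ∎

Put $\mathcal A_t[F]=\int_0^\infty t^2e^{-t\Phi}F\,d\Phi$. Then $\mathcal A_t[\Phi]\uparrow1$ as $t\to\infty$.

**Lemma 2.3.** Let $(s_k)$ give a nonconstant profile $\phi$. Let $F_\epsilon$ be bounded measurable functions with $\limsup_{s\downarrow0}|F_\epsilon|/\Phi\le C$, and suppose $t_kF_\epsilon(s_k\,\cdot)\to f_\epsilon$ pointwise. If $\limsup_{t\to\infty}|\mathcal A_t[F_\epsilon]|\to0$ as $\epsilon\to0$, then $\int gf_\epsilon\,ds\to0$ for every $g\in C_c(0,\infty)$.

*Proof.* This is Karamata's argument. Write $g=G(\phi)\phi'$, with $G$ continuous and compactly supported in the range of $\phi$. Then $\int gf_\epsilon\,ds=\lim_k\int t_k^2G(t_k\Phi)F_\epsilon\,d\Phi$. Choose a polynomial $P$ with $|G(v)-e^{-v}P(e^{-v})|\le\delta e^{-v}$. The limit has modulus at most $C\delta+C_P\limsup_t|\mathcal A_t[F_\epsilon]|$. ∎

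## 3. Linearization

Let $U(t),V(t),T(t)$ be the sums and their ratio for a Poisson($t$) sample size. If $T_n\Rightarrow T$, then $T(t)\Rightarrow T$. The substitution $y=sV(t)$ gives
$$\int_0^\infty te^{-t\psi_\epsilon}\,d\Xi_\epsilon=\int_0^\infty e^{-y}E\big[e^{i(\epsilon y)^{1/p}T(t)};V(t)>0\big]dy.\tag{3.1}$$
For $T_n$ the same identity holds with $n(1-\psi_\epsilon)^{n-1}$ in place of $te^{-t\psi_\epsilon}$. We always have
$$\operatorname{Re}\psi_\epsilon\ge\Phi,\qquad |1-\psi_\epsilon|\le1-\Phi,\qquad |d\Xi_\epsilon|\le d\Phi.$$

**Sufficiency in Theorem 3.** Take $\epsilon$ so small that $R=R(\epsilon)\ne0$. By (1.3), $\psi_\epsilon=\Xi_\epsilon/R+o(\Phi)$. So $(1-\psi_\epsilon)^{n-1}=e^{-n\Xi_\epsilon/R}+o(1)$ uniformly on $\{n\Phi\le M\}$. This range contributes $R+O(e^{-M})+o(1)$ to the integral, and the rest contributes at most $e^{-M}$.

Thus the Laplace transforms of $u\mapsto Ee^{iu^{1/p}T_n}$ converge, on a half-line, to that of $\tau$. The characteristic functions of $T_n$ therefore converge weak-\* in $L^\infty$ to that of $T$. This implies $T_n\Rightarrow T$. ∎

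For the rest of this section assume $T_n\Rightarrow T$. Then (3.1) tends to $R(\epsilon)$ as $t\to\infty$. Put
$$\Delta(\theta,q)=\Lambda(\theta,q)-\Phi(q),\qquad D_\epsilon=\Xi_\epsilon-R(\epsilon)\psi_\epsilon,\qquad\omega_j(h)=E\min(1,|hT|^j).$$

**Lemma 3.1.** There is $h_0\in(0,1]$ such that, uniformly in $|h|\le h_0$ as $s\downarrow0$,
$$\frac{|\Delta(hs^{1/p},s)|}{\Phi(s)}\le C\omega_1(h)+o(1),\qquad \frac{\operatorname{Re}\Delta(hs^{1/p},s)}{\Phi(s)}\le C\omega_2(h)+o(1).\tag{3.2}$$
Along a subsequence of any $(s_k)$, the functions $t_k\Lambda(s_k^{1/p}\theta,s_kq)$ converge locally uniformly on $\mathbb R\times\{\operatorname{Re}q>0\}$. Call the limit $\Lambda_*=\phi+\Delta_*$ a *blow-up*. For small $\theta,h$, for $\frac12\le q\le2$ and for $j=0,1$,
$$\begin{aligned}|\Delta_*(\theta+h,q)+\Delta_*(\theta-h,q)-2\Delta_*(\theta,q)|&\le C\omega_2(h),\\ |\partial_q^j\Delta_*(\theta+h,q)-\partial_q^j\Delta_*(\theta,q)|&\le C\omega_2(h)^{1/2}.\end{aligned}\tag{3.3}$$

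*Proof.* Let $z=\Delta(hs^{1/p},s)/\Phi(s)$ and $t=a/\Phi(s)$, with $1\le a\le2$. Then $\operatorname{Re}z\ge0$ and
$$1-e^{-az}=e^aE\big[(1-e^{ihT(t)(sV(t))^{1/p}})e^{-sV(t)}\big].$$
The right side has modulus at most $C\omega_1(h)+o(1)$ and real part at most $C\omega_2(h)+o(1)$. Also $\sup_a|1-e^{-az}|\ge c\min(1,|z|)$ and $\operatorname{Re}(1-e^{-z})\ge1-e^{-\operatorname{Re}z}$. This gives (3.2).

Suppress the real argument $q$. Direct computation and Cauchy–Schwarz give
$$|\Delta(\theta+h)+\Delta(\theta-h)-2\Delta(\theta)|\le2\operatorname{Re}\Delta(h),$$
$$|\Delta(\theta+h)-\Delta(\theta)|\le|\Delta(h)|+2\sqrt{\operatorname{Re}\Delta(\theta)\operatorname{Re}\Delta(h)},$$
$$|\partial_q\Delta(\theta+h)-\partial_q\Delta(\theta)|^2\le2|\Phi''|\operatorname{Re}\Delta(h).$$
The last bound holds for complex $q$ with $\operatorname{Re}q$ on the right, and $|\partial_q^j\Lambda|\le|\Phi^{(j)}(\operatorname{Re}q)|$ for $j\ge1$. With (3.2) and $\omega_1^2\le\omega_2$, these bounds give local boundedness, asymptotic equicontinuity, and (3.3). ∎

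If $\psi_\epsilon$ were real and increasing, Karamata's theorem applied to (3.1) would give $D_\epsilon=o(\Phi)$. In fact $\psi_\epsilon$ is a complex curve that may be nowhere differentiable. The next result shows that a bound on its second differences is enough.

**Proposition 3.2.** Assume $P(|T|>x)=O(1/x)$. For each $\gamma\in(0,1)$ there is $\epsilon_0(\gamma)>0$ with the following property. If $\epsilon<\epsilon_0(\gamma)$ and $\iota(s_k)\ge\gamma$ for all $k$, then $t_kD_\epsilon(s_k)\to0$.

*Proof.* The tail bound gives $\omega_2(h)\le C|h|$. Constants below depend only on $\gamma$, $p$ and the law of $T$. Write $R=R(\epsilon)$, which tends to $1$ as $\epsilon\to0$, and $\theta(s)=(\epsilon s)^{1/p}$.

*Step 1: two limit curves.* Along a subsequence, $t_k\psi_\epsilon(s_ks)\to\psi(s)$ and $t_k\Xi_\epsilon(s_ks)\to R\zeta(s)$, where
$$\psi(s)=\Lambda_*(\theta(s),s),\qquad R\zeta'(s)=\partial_q\Lambda_*(\theta(s),s).$$
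Put $g=\psi-\zeta$. We must prove $g(1)=0$.

Since $|\phi''|\le8$ on $[\frac12,\frac32]$, we have $\gamma/2\le\phi'\le2$ on $I=[s_-,s_+]$, where $s_\pm=1\pm\gamma/16$. We claim there is $\delta=\delta(\epsilon)$, tending to $0$ with $\epsilon$, such that $|\psi_\epsilon-\Phi|\le\delta\Phi$ on some interval $(0,s^*)$ and, on $I$,
$$\begin{gathered}|g|,\ |\zeta-\phi|,\ |\zeta'-\phi'|\le\delta,\qquad|\zeta'(s+x)-\zeta'(s)|\le C|x|^{1/2},\\ |g(s+x)+g(s-x)-2g(s)|\le\delta|x|.\end{gathered}\tag{3.4}$$

The bounds on $\psi_\epsilon-\Phi$ and on $\zeta'$ follow from Lemma 3.1. To control $\zeta(1)$, write $d\Xi_\epsilon=A\,d\Phi$ with $|A|\le1$. By (3.1), $\int te^{-t\Phi}(1-A)\,d\Phi$ is small for small $\epsilon$ and large $t$. Since $|1-A|^2\le2\operatorname{Re}(1-A)$, so is $\int te^{-t\Phi}|1-A|\,d\Phi$. Hence $\zeta(1)-1$ is small.

For the second differences, write $g=\Delta_*(\theta(s),s)-(\zeta-\phi)$. The last term has a small derivative. By (3.3), replacing $(\theta(s\pm x),s\pm x)$ by $(\theta(s)\pm\theta'(s)x,s)$ changes $\Delta_*$ by $O(\epsilon^{1/(2p)}|x|)$. The remaining second difference is $O(\epsilon^{1/p}|x|)$. This proves (3.4).

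*Step 2: test functions.* Let $\mu_k$ be the image of $t_k\,d\Xi_\epsilon$ on $(0,s^*)$ under $t_k\psi_\epsilon$. For small $\delta$ it is carried by the sector $S=\{|\arg v|\le\pi/8\}$, and $|\mu_k|\{|v|\le x\}\le x$. Pass to vague limits separately for $s/s_k<s_-$, for $s/s_k\in I$ and for $s/s_k>s_+$. We obtain $\mu=\mu_-+\mu_I+\mu_+$, where:

- $\mu_-$ has total mass $R\zeta(s_-)$ and lies within distance $\delta$ of $[0,\phi(s_-)]$;
- $\mu_I$ is the image of $R\,d\zeta$ on $I$ under $\psi$;
- $\mu_+$ is carried by the discs $|v-x|\le\delta x$ with $x\ge\phi(s_+)$.

By (3.1) with $t=at_k$, the measure $\mu^0=\mu-R\,dv|_{(0,\infty)}$ annihilates $e^{-av}$ for all $a>0$. Integrating against $ae^{az}da$ gives $\int(v-z)^{-2}\mu^0(dv)=0$ for $z<0$, and hence for all $z\notin S$.

For $0<h\le1$ and $v_0\in\mathbb C$ put
$$N_h(z)=\frac{e^{-z^2/h^2}}{\sqrt\pi\,h},\qquad f(v)=\int_v^{+\infty}N_h(z-v_0)\,dz.$$
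The entire function $f$ has a primitive with Gaussian decay in $-1+\{|\arg z|\le\pi/6\}$. Cauchy's formula for the derivative, on the boundary of this sector, gives $\int f\,d\mu^0=0$.

Let $v_0=1+O(\sqrt\delta)$. On the support of $\mu_-$ and on the segment $[0,\zeta(s_-)]$ we have $f=1+O(e^{-c/h^2})$. On the support of $\mu_+$ and on the ray $\zeta(s_+)+\mathbb R_+$ we have $f=O(e^{-c|v|^2/h^2})$. Deform the path in $\int_0^\infty f\,dv$ so that it runs along $\zeta(I)$. We get
$$\int_I[f(\zeta+g)-f(\zeta)]\,d\zeta=O(h^3).\tag{3.5}$$

*Step 3: choice of point and scale.* Suppose $g(1)\neq0$, and put $\sigma=\sqrt\delta$. Let $s_0$ maximize $|g(s)|-\sigma|s-1|$ on $I$. Then $g(s_0)\ne0$ and $|s_0-1|\le\sigma$. Take
$$h=|g(s_0)|/\sigma\le\sigma,\qquad v_0=\zeta(s_0),\qquad a=\zeta'(s_0).$$
By maximality, $|g(s_0+x)|\le\sigma(h+|x|)$.

Evaluate $\zeta$ and $g$ at $s_0+x$. On the segments from $\zeta-v_0$ to $\zeta+g-v_0$ and to $ax$, we have $\operatorname{Re}z^2\ge cx^2-Ch^2$. So $h|N_h|+h^2|N_h'|\le Ce^{-c'x^2/h^2}$ there.

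In (3.5), replace $f(\zeta+g)-f(\zeta)$ by $-gN_h(\zeta-v_0)$. By Taylor's formula this costs $O(\sigma^2h)$. Next replace $N_h(\zeta-v_0)\zeta'$ by $aN_h(ax)$. By the Hölder bound on $\zeta'$ this costs $O(\sigma h^{3/2})$. Thus
$$\int_{I-s_0}g(s_0+x)\,aN_h(ax)\,dx=O(\sigma^2h+\sigma h^{3/2}+h^3).$$
The kernel $aN_h(ax)$ is even and has integral $1$ over $\mathbb R$. By the last bound in (3.4), the left side is $g(s_0)+O(\sigma^2h+h^3)$. Hence $\sigma h=|g(s_0)|\le C\sigma^{3/2}h$. This is false when $\epsilon$ is small. ∎

**Corollary 3.3.** Assume $P(|T|>x)=O(1/x)$, and let $(s_k)$ give a nonconstant profile $\phi$. There is $u_0\in(0,\infty]$ such that $t_kD_\epsilon(s_ks)\to0$ whenever $\epsilon s<u_0$. If $\phi$ is good, one may take $u_0=\infty$.

*Proof.* Put $\mathcal R(w)=\int_0^\infty e^{-wu}\tau(u)\,du$. Then
$$w^{-1}D_{1/w}(uw)=\int_0^u\partial_q\Lambda(x^{1/p},xw)\,dx-\mathcal R(w)\Lambda(u^{1/p},uw).\tag{3.6}$$
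For fixed $u$, the functions $t_kD_{1/w}(s_kuw)$ are therefore holomorphic and locally bounded in $\operatorname{Re}w>0$.

Suppose that some $s$ and $\gamma$ satisfy $\iota_\phi(s)>\gamma$ and $u<s\,\epsilon_0(\gamma)$. By Proposition 3.2, these functions tend to $0$ on a real interval around $s/u$. By Vitali's theorem they tend to $0$ everywhere. This covers all small $u$, and all $u$ if $\phi$ is good. ∎

If $\liminf\iota>0$, every profile is good, so $D_\epsilon=o(\Phi)$. Since $|\psi_\epsilon|\ge\Phi$, this **completes the proof of Theorem 3**.

## 4. A rigidity lemma

Let $\chi$ be continuous on $[0,\infty)$ with $|\chi|\le1$, and let $\eta=1-\chi$. For $\operatorname{Re}z<1$ put
$$G_z(\epsilon)=\frac1{\Gamma(1-z)}\int_0^\infty\eta(\epsilon y)e^{-y}y^{-z-1}dy,\qquad \mathcal E(z,L)=\frac{e^{zL}-1}z,$$
with $\mathcal E(0,L)=L$. If $\chi(u)=e^{-cu}$, then $G_z(\epsilon)=\mathcal E(z,\log(1+c\epsilon))$ for all $z$. The lemma is a strong converse.

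**Lemma 4.1.** Suppose that
$$|\eta(u)|\le C_au^a\quad\text{for every }a\in(0,1).\tag{4.1}$$
Let $L(\epsilon)\to0$ as $\epsilon\to0$. Suppose the functions $z\mapsto G_z(\epsilon)-\mathcal E(z,L(\epsilon))$, $\epsilon>0$, have in common one of the following:

1. two real zeros $\beta<\beta'<1$;
2. a real zero $\beta<1$ of order at least two;
3. three zeros $\beta$, $\beta+i\vartheta$, $\beta-i\vartheta$, with $\beta<1$ and $\vartheta>0$.

Then $\chi$ is exponential.

*Proof.* Let $G=G_\beta$. In the three cases put, respectively,
$$N=G_{\beta'}-G,\qquad N=\partial_zG_z|_{z=\beta},\qquad N_\pm=G_{\beta\pm i\vartheta}-G.$$
Denote these one or two functions by $N_j$. Since $\mathcal E(z,L)=L+zL^2/2+\cdots$, for small $\epsilon$ we have $N_j=\mathcal N_j(G)$. Here $\mathcal N_j$ is holomorphic near $0$, vanishes to second order, and does not depend on $\chi$. For all $a<1$ close to $1$, the functions $G$ and $N_j$ are $O(\epsilon^a)$ on $(0,\infty)$, and $N_j=O(\epsilon^{2a})$ at $0$.

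For $\operatorname{Re}\zeta$ slightly below $1$, we have $\hat G_z(\zeta)=\hat\eta(\zeta)m_z(\zeta)$, where $m_z(\zeta)=\Gamma(\zeta-z)/\Gamma(1-z)$. Gauss's formula for the digamma function gives
$$\partial_z\log m_z(\zeta)=-\int_0^\infty(1-e^{-(\zeta-1)x})\frac{e^{zx}}{e^x-1}\,dx.$$
Define $\Theta(\zeta)=\int_0^\infty(1-e^{-(\zeta-1)x})\frac{n(x)}{e^x-1}dx$, where $n(x)\ge0$ is, respectively,
$$(e^{\beta'x}-e^{\beta x})/x,\qquad e^{\beta x},\qquad 2e^{\beta x}(1-\cos\vartheta x)/x.$$
With $A_\pm=m_{\beta\pm i\vartheta}/m_\beta$, the three cases give
$$\hat N=(e^{-\Theta}-1)\hat G,\qquad\hat N=-\Theta\hat G,\qquad A_-\hat N_++\hat N_-=(A_+A_--1)\hat G=(e^{\Theta}-1)\hat G.$$

We have $\Theta(1)=0$ and $\Theta'(1)>0$, and $\operatorname{Re}\Theta>0$ elsewhere in $\operatorname{Re}\zeta\ge1$. Let $|\zeta|\to\infty$ in a slightly larger half-plane and use Stirling's formula. In cases 1 and 2, $\operatorname{Re}\Theta\to\infty$. In case 3, $\Theta$ tends to a positive constant and $A_-$ is bounded. In all cases, therefore,
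$$\hat G=\sum_j\Big(\frac{c_j}{\zeta-1}+q_j(\zeta)\Big)\hat N_j,$$
where the $q_j$ are bounded and holomorphic in a half-plane $\operatorname{Re}\zeta>1-\delta$. Mellin inversion gives, for a constant $c$,
$$G(\epsilon)=c\epsilon+\sum_j\Big(c_j\,\epsilon\int_0^\epsilon N_j(x)x^{-2}dx+\mathcal Q_jN_j(\epsilon)\Big),\tag{4.2}$$
where $\mathcal Q_j$ is the Mellin multiplier with symbol $q_j$.

Put $\|F\|_x^2=\int_0^x|F|^2\epsilon^{-4}d\epsilon$. By Plancherel's theorem on $\operatorname{Re}\zeta=3/2$, $\mathcal Q_j$ is bounded for $\|\cdot\|_\infty$. By the Paley–Wiener theorem, the values of $\mathcal Q_jF$ on $(0,x)$ depend only on those of $F$ on $(0,x)$. Together with Hardy's inequality, this shows that the operators in (4.2) are bounded for $\|\cdot\|_x$, uniformly in $x$.

In particular $\|G-c\epsilon\|_1<\infty$. As $\operatorname{Re}G\ge0$, we get $\operatorname{Re}c\ge0$. So $\chi^*(u)=e^{-cu}$ satisfies the hypotheses of the lemma, and its function $G^*$ satisfies (4.2) with the same $c$. Subtracting, we find for small $x$
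$$\|G-G^*\|_x\le C\sup_{(0,x)}(|G|+|G^*|)\;\|G-G^*\|_x<\infty.$$
Hence $G=G^*$ near $0$. Uniqueness for Laplace transforms gives $\chi=\chi^*$. ∎

**Proof of Theorem 4.** By projecting, we may assume $d=1$. Take $p=1$, $T\sim\alpha$, $X\sim\mu_s=\mu_t$, and $L(\epsilon)=E\log(1-i\epsilon T)$. The Cifarelli–Regazzini identity ([4]; see [11, Prop. 3.1]) states that $E(1-i\epsilon X)^{-t}=e^{-tL(\epsilon)}$. Equivalently, $G_{-t}=\mathcal E(-t,L)$. Likewise $G_{-s}=\mathcal E(-s,L)$; for $s=0$ this is Frullani's formula.

We show that $E|T|^a<\infty$ for every $a\in(0,1)$. We may assume $ET^2=\infty$. Then $h^2=o(\omega_2(h))$, and $\omega_1(h)\le hM+(\omega_2(h)P(|T|>M))^{1/2}$ for every $M$. So
$$ET^2=\infty\quad\Longrightarrow\quad\omega_1(h)^2=o(\omega_2(h))\quad(h\downarrow0).\tag{4.3}$$
Put $r=\operatorname{Re}L$. Then $|L|^2=o(r)$, so $\operatorname{Re}G_{-s}\sim\operatorname{Re}G_{-t}\sim r$ at $0$.

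Now $G_{-t}(\epsilon)=E[\eta(\epsilon\Gamma_{1+t})/\Gamma_{1+t}]$. Hence $G_{-s}(\epsilon)=E[G_{-t}(\epsilon B)/B]$ with $B\sim\mathrm{Beta}(1+s,t-s)$. Choose $b>0$ with $E[B^{a-1};B>b]>1$. We have
$$(1+o(1))\,r(\epsilon)\ge E[r(\epsilon B)/B;\,B>b].$$
Integration gives constants $\gamma>1$ and $\epsilon_0>0$ such that, for all small $\epsilon_1$,
$$\int_{\epsilon_1}^{\epsilon_0}r\,\epsilon^{-a-1}d\epsilon\ge\gamma\int_{\epsilon_1}^{b\epsilon_0}r\,\epsilon^{-a-1}d\epsilon.$$
These integrals must stay bounded as $\epsilon_1\to0$. So $E|T|^a<\infty$.

If $P_j$ are the Dirichlet weights, then $E|X|^a\le E|T|^a\,E\sum_jP_j^a<\infty$. So (4.1) holds, and case 1 of Lemma 4.1 gives $\chi(u)=e^{-cu}$. Therefore $L=\log(1+c\epsilon)$ and $E(1-i\epsilon T)^{-1}=1-\epsilon L'=1/(1+c\epsilon)$. This means $\tau(u)=e^{-cu}$. ∎

## 5. Theorem 1: convergence forces regular variation

Let $U=XY$ and $V=Y^p$, with $\chi$ not exponential, and let $T_n\Rightarrow T$. **We suppose that $\iota$ does not converge, and derive a contradiction.**

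Put $J_\epsilon=\psi_\epsilon-\Xi_\epsilon$. By independence, $J_\epsilon(s)=Ej_\epsilon(sV)$ and $D_\epsilon(s)=Ek_\epsilon(sV)$, where
$$j_\epsilon(y)=\eta(\epsilon y)e^{-y}+\int_0^y\eta(\epsilon x)e^{-x}dx,\qquad k_\epsilon(y)=(1-R(\epsilon))(1-\chi(\epsilon y)e^{-y})-j_\epsilon(y).$$
Write $\eta_1=\operatorname{Re}\eta\ge0$ and $r(\epsilon)=1-\operatorname{Re}R(\epsilon)\asymp\omega_2(\epsilon^{1/p})$. Let $\omega_j^X$ be $\omega_j$ with $X$ in place of $T$.

Take a profile with $\nu((0,\infty))>0$. By (3.2), for small $\epsilon$ and $1\le s\le2$ we have $\int\eta_1(\epsilon sy)e^{-sy}\nu(dy)\le Cr(\epsilon)$. Averaging over $s$ gives
$$\omega_2^X(h)\le C\omega_2(h)\quad(h\le1),\qquad\text{hence}\qquad\eta_1(\epsilon x)\le C(1+x^2)r(\epsilon)\quad(\epsilon\le1).\tag{5.1}$$
In particular $r>0$, and $X$ has every moment of order at most $2$ that $T$ has.

Put $B=\Phi-\Xi_\epsilon$. By (3.1),
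$$1-R(\epsilon)=\int te^{-t\Phi}\big(1-e^{-t(\psi_\epsilon-\Phi)}\big)d\Phi+\int te^{-t\psi_\epsilon}dB+o(1).$$
The total variation of $B$ on $(0,s)$ is at most $C\omega_1^X(\epsilon^{1/p})\Phi(s)$. Expand in $\psi_\epsilon-\Phi$ using (3.2), and integrate $\int te^{-t\Phi}dB$ by parts. For small $\epsilon$ this gives
$$\limsup_{t\to\infty}\big|\mathcal A_t[J_\epsilon]-(1-R(\epsilon))\big|\le C\big[\omega_1(\omega_1+\omega_1^X)\big](\epsilon^{1/p}).\tag{5.2}$$

Finally let $Q_z(y)=y^ze^{-y}+\int_0^yx^ze^{-x}dx$. Then $Q_0=1$. For $0<z<1$ and $B_z\sim\mathrm{Beta}(z,1-z)$,
$$Q_z(y)=\int_0^yzx^{z-1}e^{-x}dx=\Gamma(1+z)\,E(1-e^{-y/B_z}).\tag{5.3}$$

### Step 1. An impossible equation

*There are no $\rho\in[0,1)$ and $A\ge0$ such that every nonconstant profile satisfies*
$$\phi(s)=C_\phi s^\rho+\int AQ_\rho(sy)\,\nu(dy)\quad\text{with some }C_\phi\ge0.\tag{5.4}$$

If $A=0$ or $\rho=0$, then $\phi=s^\rho$, contrary to Lemma 2.2(i). Otherwise $\phi(s)/s^\rho$ is nonincreasing, so $\mathsf d=0$. By (5.3), $\phi(s)=C_\phi s^\rho+A\Gamma(1+\rho)E\phi(s/B_\rho)$. Since $EB_\rho^{-\rho}=\infty$, we must have $C_\phi=0$. The resulting equation contradicts Lemma 2.2(iii).

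### Step 2. The limit has moments

*Either $ET^2<\infty$, or $p\le2$ and $E|T|^a<\infty$ for all $0<a<p$.*

Suppose not. Then $ET^2=\infty$ and $\rho=p^{-1}\sup\{a\ge0:E|T|^a<\infty\}<1$. The integral $\int_0^1r\,\epsilon^{-z-1}d\epsilon$ converges for $z<\rho$ and diverges for $z>\rho$. By (4.3) and (5.1), the right side of (5.2) is $o(r(\epsilon))$.

Take a blow-up with nonconstant profile, and put $W(u)=\operatorname{Re}\Delta_*(u^{1/p},1)$. Then $W=O(r)$ at $0$, and $W(u)\ge\int\eta_1(uy)e^{-y}\nu(dy)$. By (2.1), $t_k\operatorname{Re}J_\epsilon(s_ks)$ tends to
$$J^*_\epsilon(s)=W(\epsilon s)+\int\Big[\eta_1(\epsilon sy)(e^{-sy}-e^{-y})+\int_0^{sy}\eta_1(\epsilon x)e^{-x}dx\Big]\nu(dy).$$
Lemma 2.3, applied to $\operatorname{Re}J_\epsilon/r(\epsilon)-\Phi$, gives
$$\int g(s)\big(J_\epsilon^*(s)-r(\epsilon)\phi(s)\big)ds=o(r(\epsilon)),\qquad g\in C_c(0,\infty).\tag{5.5}$$

We now average over $\epsilon$. Let $M_n[F]=\int_0^1Fw_n\,d\epsilon/\epsilon$, where
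$$w_n(\epsilon)=c_n\epsilon^{-\rho}\min(\epsilon^{-1/n},\ell_n\epsilon^{1/n}).$$
The constant $c_n$ is fixed by $M_n[r]=1$, and $\ell_n$ is taken so large that $c_n\le1/n$. Then $w_n\to0$ locally uniformly on $(0,\infty)$, and $w_n(\epsilon/\lambda)/w_n(\epsilon)\to\lambda^\rho$ uniformly in $\epsilon$. For locally bounded $F$ it follows that:

- if $F=o(r)$ at $0$, then $M_n[F]\to0$;
- if $F=O(r)$ at $0$, then $M_n[F(\lambda\,\cdot)]-\lambda^\rho M_n[F]\to0$.

Pass to a subsequence with $M_n[\eta_1]\to A$; this choice does not depend on the profile. Pass to a further one with $M_n[W]\to C'$. Apply $M_n$ to (5.5), using (5.1) for dominated convergence. We obtain
$$\phi(s)=C's^\rho+A\int\big[Q_\rho(sy)-(sy)^\rho e^{-y}\big]\nu(dy).$$
By Fatou's lemma, $C'\ge\int Ay^\rho e^{-y}\nu(dy)$. So (5.4) holds, contrary to Step 1.

### Step 3. The bounds P(|T|>x)=O(1/x) and (4.1) hold

*Case $p>1$.* The tail bound follows from Step 2. Suppose that $EX\neq0$ or $p>2$. Then $\eta(u)\sim cu^\rho$ with $c\ne0$ and $\rho<1$, where $\rho=1/p$ or $2/p$.

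For a fixed small $\epsilon$ we have $\operatorname{Re}(\eta(\epsilon y)/c)\ge(\epsilon y)^\rho/2$ on $(0,1]$. So (3.2) gives $E\min(1,(sV)^\rho)\le C\Phi(s)$. By Lemma 2.1 and Corollary 3.3, every nonconstant profile has $\mathsf d=0$ and satisfies $\int k_\epsilon(sy)\nu(dy)=0$ for $\epsilon s<u_0$. Dividing by $c\epsilon^\rho$ and letting $\epsilon\to0$ gives
$$\int Q_\rho(sy)\,\nu(dy)=\phi(s)\lim_{\epsilon\to0}\frac{1-R(\epsilon)}{c\epsilon^\rho}.$$
This contradicts Step 1. So $EX=0$ and $p\le2$, and (4.1) follows from Step 2.

*Case $p=1$.* Step 2 gives (4.1). Suppose first that $\limsup\iota=1$. Along a sequence giving the profile $s$, we have $s_kV(at_k)\to a$ in probability, so $s_kU(at_k)\Rightarrow aT$. By independence of increments, $\tau(a+a')=\tau(a)\tau(a')$. Thus $T$ is Cauchy or constant, and the tail bound holds.

Otherwise $\Phi$ has growth $b<1$. The functions
$$m_t(z)=\mathcal A_t[s\mapsto EQ_z(sV)]/\Gamma(1+z)$$
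form a normal family on $\operatorname{Re}z>b$, and $m_t(1)\to1$. By (5.3),
$$m_t'(1)=-\mathcal A_t[\mathcal L\Phi],\qquad\text{where}\quad\mathcal Lf(s)=\int_0^1\frac{f(s/y)-f(s)}{1-y}\,dy.$$
If $m_t'(1)$ converged, Lemma 2.3 would give $\mathcal L\phi=c\phi$ for all nonconstant profiles, contrary to Lemma 2.2(iii). So two subsequential limits of $m_t$ have different derivatives at $1$.

The functions $\mathcal A_t[\operatorname{Re}J_\epsilon]-r(\epsilon)$ are bounded by $C_a\epsilon^a$ for every $a\in(b,1)$. By (5.2), their weak-\* limits are $O(\epsilon^{3/2})$ at $0$. Take Mellin transforms in $\epsilon$. For each subsequential limit $m$, the function $\Gamma(1+z)m(z)\hat\eta_1(z)-\hat r(z)$ then extends holomorphically across $z=1$. Subtracting these functions for the two limits shows that $\hat\eta_1$, and hence $\hat r$, has at most a simple pole at $1$.

Put $f(x)=e^xr(e^{-x})\ge0$ for $x>0$. For some constant $A$, the Laplace transform of $f-A$ extends holomorphically to a neighbourhood of $0$. Let $F$ be a Fejér kernel with sufficiently small spectrum. As in the Wiener–Ikehara argument [9], Parseval's formula bounds $\int_0^\infty(f(x)-A)e^{-\delta x}F(x-y)\,dx$ uniformly in $y$ and in small $\delta>0$. By positivity, $\sup_{y>0}\int_y^{y+1}f<\infty$.

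The function $r(\epsilon)=E[\epsilon^2T^2/(1+\epsilon^2T^2)]$ is monotone. So $r(\epsilon)=O(\epsilon)$, which gives the tail bound.

### Step 4. The function τ is not exponential

Corollary 3.3 now applies. Pass to the limit in (3.6), divide by $\mathcal R(w)$, and differentiate in $w$. For every nonconstant profile, every $u<u_0$ and all large $w$,
$$\partial_w\,\frac{\mathsf d\,u+\int\nu(dy)\int_0^{uy}\chi(x)e^{-wx}dx}{\mathcal R(w)}=\mathsf d\,u+\int_{(0,\infty)}uy\,\chi(uy)e^{-uwy}\,\nu(dy).\tag{5.6}$$

Suppose $\tau(u)=e^{-cu}$, so that $1/\mathcal R=w+c$. Put $N(x)=\nu((x/u,\infty])$. Inverting the Laplace transforms in (5.6) gives $d(\chi N)+c\chi N\,dx=\chi\,dN$, as distributions on $(0,\infty)$. So on $\{N>0\}$ the function $\chi$ has locally bounded variation and $d\chi=-c\chi\,dx$. Thus $\chi(x)=e^{-cx}$ wherever $N(x)>0$.

Since $\chi$ is not exponential, two conclusions follow. First, for every nonconstant profile the measure $\nu$ has bounded support. Rescaling such a profile at $0$ shows that $s$ is a profile. Second, every good profile has $\nu=0$, and so equals $s$. Together these contradict Lemma 2.2(ii).

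So $\tau$ is not exponential, that is, $\partial_w(1/\mathcal R)\not\equiv1$. By (5.6), $s$ is then not a profile. Hence $\Phi$ has growth $b<1$. By Lemma 2.1 and (4.1), every nonconstant profile has $\mathsf d=0$ and
$$\int_{(0,\infty]}k_\epsilon(sy)\,\nu(dy)=0\qquad(\epsilon s<u_0).\tag{5.7}$$

### Step 5. Solving the linear equation

For $\operatorname{Re}z<1$ put
$$H_\epsilon(z)=(1-R(\epsilon))(1+zG_z(\epsilon))-\epsilon\,\partial_\epsilon G_z(\epsilon).$$
Direct computation gives $z\hat k_\epsilon(z)=\Gamma(1-z)H_\epsilon(z)$ for $0<\operatorname{Re}z<1$, and $H_\epsilon(0)=k_\epsilon(\infty)$. Let $L(\epsilon)=\int_0^\epsilon(1-R(x))\,dx/x$, which converges by Step 2. Read the definition of $H_\epsilon$ as a linear differential equation for $G_z$. Its solution is
$$G_z(\epsilon)-\mathcal E(z,L(\epsilon))=-\int_0^\epsilon e^{z(L(\epsilon)-L(x))}H_x(z)\,\frac{dx}x.$$
Let $\mathcal Z$ be the set of common zeros of all the $H_\epsilon$, counted with multiplicity. By Lemma 4.1, $\mathcal Z$ contains at most one real point $\beta$. This point is simple, and $\mathcal Z$ contains no pair $\beta\pm i\vartheta$ with $\vartheta>0$. In particular some $H_\epsilon\not\equiv0$.

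Fix a nonconstant profile. Letting $s\to0$ in (5.7) gives
$$\nu(\{\infty\})\,H_\epsilon(0)=0\quad\text{for all }\epsilon.\tag{5.8}$$
So (5.7), and with it (5.6), also holds for the restriction $\nu^0$ of $\nu$ to $(0,\infty)$.

Put $F(z)=\int_{(1,\infty)}y^z\nu(dy)$. For $\lambda>1$ let
$$\ell(y)=k_\epsilon(\lambda y)-k_\epsilon(y),\qquad g(s)=\int_{(1,\infty)}\ell(sy)\,\nu(dy).$$
Both functions decay exponentially at infinity. By (5.7), for small $s$,
$$g(s)=-\int_{(0,1]}\ell(sy)\,\nu(dy).\tag{5.9}$$
So both are $O(s^a)$ at $0$ for every $a<1$. Hence $\hat g$ and $\hat\ell$ are holomorphic for $\operatorname{Re}z<1$. For $\operatorname{Re}z<0$ we have
$$\hat g(z)=\hat\ell(z)F(z),\qquad\hat\ell(z)=\frac{\lambda^z-1}z\,\Gamma(1-z)H_\epsilon(z).$$
As $\lambda$ and $\epsilon$ are arbitrary, $F$ extends meromorphically to $\operatorname{Re}z<1$, and its poles lie in $\mathcal Z$, with multiplicity.

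Let $\beta\in[0,\infty]$ be the abscissa of convergence of $F$. Suppose $\beta\ge1$. Then $\phi^0=\phi-\phi(0+)$ is $O(s^a)$ for all $a<1$, so $\limsup_{s\to0}\iota_{\phi^0}=1$. Hence $\phi^0(u_ns)/\phi^0(u_n)\to s$ for some $u_n\to0$. Take (5.6) for $\nu^0$ at $u=u_n$, and divide by $\phi^0(u_n)$. In the limit $\partial_w(1/\mathcal R)=1$, contrary to Step 4.

So $\beta<1$, and $\beta$ is a pole of $F$ by Landau's theorem. Since $F$ is bounded on $\operatorname{Re}z<0$, we have $\beta>0$. Thus $\beta$ is the unique real point of $\mathcal Z$, and it does not depend on the profile. By (5.8), $\nu(\{\infty\})=0$. Therefore $\phi(s)=O(s^{\beta/2})$ at $0$.

*A good profile exists.* Choose $u_n\to0$ such that $u_n$ minimizes $\phi(s)s^{-\beta/4}$ on $[u_n,1]$. A limit of $\phi(u_n\,\cdot)/\phi(u_n)$ is at least $s^{\beta/4}$ on $[1,\infty)$, so it is good.

*Every good profile equals $s^\beta$.* For a good profile, (5.9) holds for all $s$. So $F$ is also the continuation of $-\int_{(0,1]}y^z\nu(dy)$, which converges for $\operatorname{Re}z>b$. By Landau's theorem, the abscissa of this integral is a real pole of $F$, so it equals $\beta$.

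Thus $F$ is meromorphic in $\mathbb C$, with all its poles on the line $\operatorname{Re}z=\beta$. The poles are symmetric under conjugation. So the only one is the simple pole at $\beta$. The two integral representations give
$$|F(z)|\le|F(\operatorname{Re}z)|\le C(1+|\operatorname{Re}z-\beta|^{-1}).$$

For a suitable $A$, the function $F_0=F-A/(\beta-z)$ is entire and obeys a bound of the same form. Averaging the subharmonic function $|F_0|^{1/2}$ over unit discs shows that $F_0$ is bounded. It tends to $0$ as $z\to-\infty$, so $F_0=0$. Hence $\nu(dy)=Ay^{-\beta-1}dy$ and $\phi=s^\beta$.

The two italicized statements contradict Lemma 2.2(ii). **So $\iota$ converges, and $\Phi$ is regularly varying.** ∎

## 6. Theorem 1: the classification

By Section 5 we may assume that $\Phi$ is regularly varying with index $\beta\in[0,1]$.

**Case $\beta>0$.** We have
$$\Lambda(s^{1/p},sw)=\Lambda(s^{1/p},0)+E[\chi(sV)(1-e^{-swV})].$$
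The last term, divided by $\Phi(s)$, tends to $K(w)$.

Suppose that $\kappa$ exists. Then both marginals in (1.1) converge, and so does the joint Fourier–Laplace transform. So (1.1) holds. The second coordinate has an almost surely positive limit, so $T_n$ converges.

Conversely, let $T_n\Rightarrow T$. Every blow-up has the form $\Lambda_*(u^{1/p},uw)=u^\beta(\kappa(u)+K(w))$. Here $\kappa(u)=\lim\Lambda((s_ku)^{1/p},0)/\Phi(s_ku)$ is continuous, with nonnegative real part.

Pass to the limit in (3.1) with $t=at_k$ and $\epsilon=1/w$. The bound $te^{-t\Phi}d\Phi$ controls both ends of the integral. The result is
$$\mathcal R(w)=\frac{K'(w)}\beta\int_0^\infty e^{-vK(w)}\exp\{-v\,\kappa((v/a)^{1/\beta})\}\,dv.$$
We have $K(w)\sim w^\beta$ as $w\to\infty$. By uniqueness for Laplace transforms, the last exponential therefore depends neither on $a$ nor on the blow-up. So $\kappa(u)$ is one constant, common to all blow-ups. This proves (a) and (1.2).

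**Case $\beta=0$.** Put $x=s^{-1/p}$, so that $\Phi(s)\sim P(Y>x)$. Let $T_n\Rightarrow T$. Since $\phi\equiv1$, every blow-up is independent of $q$. Letting $q\to\infty$ and using (3.2) gives $\Delta_*=0$. Average $\operatorname{Re}\Delta(hs^{1/p},s)$ over $h\in[0,1]$ to get
$$E[\min(1,U^2/x^2)e^{-sV}]=o(\Phi(s)).$$
This implies (b).

Conversely, assume (b). By Karamata's theorem,
$$E[\min(1,|U|/x);Y\le x]\le\frac1x\int_0^x\big[P(|U|>y\ge Y)+P(y<Y\le x)\big]dy=o(P(Y>x)).$$
Also $E[e^{-sV};Y>x]=o(\Phi(s))$. Hence $\psi_\epsilon\sim\Phi$. By (2.1), $\Xi_\epsilon/\Phi\to\int_0^\infty\chi(\epsilon y)e^{-y}dy$. The sufficiency part of Theorem 3 gives $T_n\Rightarrow X$. ∎

## 7. Proof of Theorem 2

Let $T_n\Rightarrow T$. The second bound in (3.2), at $h=h_0$, gives
$$E\min(1,(sV)^{2/p})\le C\Phi(s).\tag{7.1}$$
Since $p>1$, for complex $h$ in a bounded set we have $|1-e^{ihx}+ihx|e^{-|x|^p}\le C|h|^2\min(1,x^2)$. Hence
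$$\Delta(hs^{1/p},s)=-ih\,E[s^{1/p}Ze^{-sV}]+O(|h|^2\Phi(s)).$$
The first bound in (3.2), at $h=h_0$, shows that the expectation is $O(\Phi(s))$. So $|\Delta(hs^{1/p},s)|\le C|h|\Phi(s)$ for all $s>0$ and bounded complex $h$. Also $|\partial_q\Lambda(hs^{1/p},s)|\le C\Phi'(s/2)$.

As a function of $h=\epsilon^{1/p}$, the left side of (3.1) is therefore holomorphic and bounded in a disc about $0$, uniformly in $t$. For real $h$ of either sign it tends to $E\exp(ih\Gamma_1^{1/p}T)$, with $\Gamma_1$ independent of $T$. So $T$ has all moments, Corollary 3.3 applies, and
$$p(1-1/R)=\sum_{n\ge1}c_n(ih)^n\quad\text{with real }c_n.$$

By the same bounds, every blow-up is entire in $\theta$:
$$\Lambda_*(\theta,q)=\phi(q)-\sum_{n\ge1}\frac{(i\theta)^n}{n!}M_n(q),\qquad M_n(q)=\lim t_kE[(s_k^{1/p}Z)^ne^{-qs_kV}].$$
Let $\phi$ be nonconstant. Differentiate the limit identity of Corollary 3.3 in $s$. For small $\theta>0$ this gives $\theta\,\partial_\theta\Lambda_*=p(1/R-1)\,q\,\partial_q\Lambda_*$, with $R$ evaluated at $h=\theta q^{-1/p}$. Comparing coefficients,
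$$\frac{M_n}{(n-1)!}=c_nq^{1-n/p}\phi'-\sum_{m=1}^{n-1}c_{n-m}\,q^{1-(n-m)/p}\frac{M_m'}{m!}.\tag{7.2}$$
Put $f=q\phi'$. The cases $n=1,2$ give
$$q^{2/p}M_2=(c_2+c_1^2/p)f-c_1^2\,qf'.\tag{7.3}$$

Suppose $p\ne2$, and put $a=2/p$. Then $M_2(q)=\int y^ae^{-qy}\nu(dy)$. For $p<2$ this follows from (2.1). For $p>2$ it follows from (7.1) and Lemma 2.1, which also give $\mathsf d=0$. Euler's integral for $y^{a-1}$ yields
$$q^aM_2(q)=\Gamma(a)f(q)+\frac1{\Gamma(1-a)}\int_1^\infty\frac{f(\lambda q)-f(q)}{\lambda(\lambda-1)^a}\,d\lambda.$$
(For $a>1$ the drift contributes nothing to the right side.) So (7.3) has the form considered in Lemma 2.2(iii).

Suppose $p=2$. Then $M_2=\phi'$ and $M_4=-\phi''$. If $c_1\ne0$, then (7.3) again has that form. If $c_1=0$, then $M_1=0$ and $c_2=1$. In this case (7.2) with $n=4$ reads $qf'=(1+3c_4)f$, which also has that form.

In every case Lemma 2.2(iii) shows that $\iota$ converges, say to $\beta$. If $\beta=0$, the tail of $|Z|$ is slowly varying. If $\beta>0$, then $\phi(q)=q^\beta$, and (7.2) determines all the $M_n$. So the blow-up is unique. The pairs in (1.1) are tight, because $T_n$ and the second coordinate are. Their Fourier–Laplace transforms converge to $e^{-\Lambda_*}$, which proves (1.1). ∎

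## References

1. N. H. Bingham, C. M. Goldie, J. L. Teugels, *Regular Variation*, Cambridge University Press, 1987.
2. L. Breiman, On some limit theorems similar to the arc-sin law, *Theory Probab. Appl.* 10 (1965).
3. G. P. Chistyakov, F. Götze, Limit distributions of Studentized means, *Ann. Probab.* 32 (2004), 28–77.
4. D. M. Cifarelli, E. Regazzini, Distribution functions of means of a Dirichlet process, *Ann. Statist.* 18 (1990).
5. J. Deny, Sur l'équation de convolution μ = μ∗σ, *Séminaire Brelot–Choquet–Deny* 4 (1959–60).
6. D. Drasin, D. F. Shea, Convolution inequalities, regular variation and exceptional sets, *J. Analyse Math.* 29 (1976).
7. E. Giné, F. Götze, D. M. Mason, When is the Student t-statistic asymptotically standard normal?, *Ann. Probab.* 25 (1997), 1514–1531.
8. P. Kevei, D. M. Mason, On the Breiman conjecture, *Acta Sci. Math. (Szeged)* 82 (2016).
9. J. Korevaar, *Tauberian Theory*, Springer, 2004.
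10. J. Lenzi, Breiman's conjecture and normalized jumps of subordinators, arXiv preprint, 2026.
11. G. Letac, M. Piccioni, The Dirichlet curve of a probability in ℝᵈ, arXiv:1405.4744; published as Dirichlet curves, convex order and Cauchy distribution, *Bernoulli* 24 (2018). Numbering follows the arXiv version.
12. A. Lijoi, E. Regazzini, Means of a Dirichlet process and multiple hypergeometric functions, *Ann. Probab.* 32 (2004).
13. B. F. Logan, C. L. Mallows, S. O. Rice, L. A. Shepp, Limit distributions of self-normalized sums, *Ann. Probab.* 1 (1973).
14. D. M. Mason, J. Zinn, When does a randomly weighted self-normalized sum converge in distribution?, *Electron. Comm. Probab.* 10 (2005).
15. V. Pavlenkov, Subsequential version of Breiman's conjecture, arXiv:2610.29551.
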